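\documentclass[journal]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb,amsthm}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfB}{\boldsymbol{B}}
\newcommand{\bfC}{\boldsymbol{C}}
\newcommand{\bfD}{\boldsymbol{D}}
\newcommand{\bfE}{\boldsymbol{E}}
\newcommand{\bfF}{\boldsymbol{F}}
\newcommand{\bfG}{\boldsymbol{G}}
\newcommand{\bfH}{\boldsymbol{H}}
\newcommand{\bfO}{\boldsymbol{O}}
\newcommand{\bfP}{\boldsymbol{P}}
\newcommand{\bfQ}{\boldsymbol{Q}}
\newcommand{\bfR}{\boldsymbol{R}}
\newcommand{\bfS}{\boldsymbol{S}}
\newcommand{\bfU}{\boldsymbol{U}}
\newcommand{\bfV}{\boldsymbol{V}}
\newcommand{\bfh}{\boldsymbol{h}}
\newcommand{\bfy}{\boldsymbol{y}}
\newcommand{\bfPi}{\boldsymbol{\varPi}}
\newcommand{\bfPhi}{\boldsymbol{\varPhi}}
\newcommand{\bftau}{\boldsymbol{\tau}}
\newcommand{\brI}{\mathbf{I}}
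\newcommand{\brJ}{\mathbf{J}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{{\operatorname{op}}}
\newcommand{\Fro}{{\operatorname{Fro}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ETF}{\operatorname{ETF}}
\newcommand{\EITFF}{\operatorname{EITFF}}
\newcommand{\set}[1]{\{{#1}\}}
\newcommand{\norm}[1]{\|{#1}\|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\thetheorem}{\arabic{section}.\arabic{theorem}}

\begin{document}
\title{Complex equiangular tight frames exist in almost every size}
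\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An equiangular tight frame (ETF) is an arrangement of $n$ lines in a $d$-dimensional space that meets the Welch bound.
These optimal codes have long been regarded as rare.
We show that for every $\eps>0$ and all sufficiently large $n$,
a complex ETF exists for every integer $d$ between $\eps n$ and $(1-\eps)n$.
In particular, complex ETFs exist for a set of pairs $(d,n)$ of density one.
This yields equi-isoclinic tight fusion frames in the same range for every subspace dimension,
disproves a divisibility conjecture of Fickus,
and proves a conjecture of Cohn, Kumar and Minton on quaternionic simplices.
We obtain these ETFs by conjugating a sparse real projection with unitaries built from Hadamard matrices and solutions of the Radon--Hurwitz equations.
\end{abstract}

\section{Introduction}

Let $\bbF\in\set{\bbR,\bbC}$, and consider $n\geq2$ subspaces of $\bbF^d$ of common dimension $r$,
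the $i$th being the image of a $d\times r$ matrix $\bfPhi_i$ with orthonormal columns.
Both block sparse recovery and Grassmannian packing call for the matrices $\bfPhi_i^*\bfPhi_j^{}$ to be small.
The \textit{Welch bound}~\cite{LemmensS73,Welch74} limits how small they can be:
\begin{equation}
\label{eq.Welch}
\max_{i\neq j}\norm{\bfPhi_i^*\bfPhi_j^{}}_\op^2\geq\tfrac{nr-d}{d(n-1)}.
\end{equation}
Subspaces that attain equality form an \textit{equi-isoclinic tight fusion frame}, or $\EITFF_\bbF(d,r,n)$.
When $r=1$, this is an \textit{equiangular tight frame}, or $\ETF_\bbF(d,n)$.

The basic problem of the subject is to decide when equality in~\eqref{eq.Welch} is possible.
Fickus, Gomez-Leos and Iverson~\cite{FickusGI25}, extending work of Lemmens and Seidel~\cite{LemmensS73},
solve it for $d=2r$ by means of Radon--Hurwitz theory,
and point to complex ETFs as a case where little is understood.
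Known families of ETFs come from difference sets, conference matrices and block designs, among other sources~\cite{StrohmerH03,XiaZG05,FickusMT12,FickusJ19};
see~\cite{FickusM16} for a survey, and~\cite{FickusIJM24,FallonI26} for recent families with $r>1$.
To our knowledge, complex ETFs were not known to exist for any set of pairs $(d,n)$ of positive density.
Even the case $n=2d$, where Fallon and Iverson~\cite{FallonI25} conjecture that they always exist,
has been approached one arithmetic family at a time~\cite{IversonJM24,Glazyrin26}.

The prevailing expectation has been that this scarcity is genuine.
Real ETFs obey strong integrality conditions, and numerical searches find complex ones for very few pairs~\cite{SustikTDH07}.
The known obstructions in the complex case apply only when $d$ or $n-d$ is at most about $\sqrt n$,
but they have been conjectured to be far from sufficient~\cite{FickusJM26}.
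Specifically, Fickus conjectured that an $\ETF_\bbC(d,n)$ exists only if one of $d$, $n-d$ and $n-1$ divides the product of the other two~\cite{Mixon15}.
Cohn, Kumar and Minton~\cite[Section~4]{CohnKM16} observed that a parameter count becomes favorable over the quaternions,
and conjectured that quaternionic ETFs exist whenever
\begin{equation}
\label{eq.CKM}
(4-2\sqrt2+o(1))d\leq n\leq(4+2\sqrt2-o(1))d.
\end{equation}

We show that complex ETFs are in fact abundant.
Our main result, Theorem~\ref{thm.main}, states that for every $\eps>0$ there is an $n_0(\eps)$ such that an $\ETF_\bbC(d,n)$ exists whenever
\begin{equation}
\label{eq.range}
n\geq n_0(\eps),\qquad \eps n\leq d\leq(1-\eps)n.
\end{equation}
There is no arithmetic condition on $d$ or $n$.
In Corollary~\ref{cor.main} we deduce that Fickus's conjecture is false,
that the conjecture of Cohn, Kumar and Minton is true,
and that for large $n$ an $\EITFF_\bbF(d,r,n)$ exists whenever $d/r$ is an integer in $[\eps n,(1-\eps)n]$,
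provided that $r$ is even if $\bbF=\bbR$.

The closest earlier construction is that of Steiner ETFs~\cite{FickusMT12}, which has roots in~\cite{GoethalsS70}.
There, the vectors of a sparse tight frame are divided into classes,
any two classes interact through a single nonzero inner product,
and Hadamard matrices spread that inner product over a whole block of the Gram matrix.
This forces integrality.
We instead let two classes interact through any bounded number of inner products, of essentially arbitrary sizes.
In Section~III, we show how to spread these evenly over a block (Theorem~\ref{thm.flatten}),
using linear combinations of Radon--Hurwitz matrices to supply continuous parameters.
After that, only the sum of their squares matters.
In Section~IV, we build sparse frames in which these sums are prescribed (Theorem~\ref{thm.skeleton}).
In Section~V, we treat the diagonal blocks and remove the remaining divisibility conditions.
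The overall plan, in which an approximate solution is corrected by structures set aside in advance,
follows the absorbing method of design theory~\cite{Keevash14}.

These results are asymptotic.
The threshold $n_0(\eps)$ produced by the proof is enormous,
so~\eqref{eq.range} neither conflicts with the numerical evidence nor gives sensing matrices of practical size.
The next section collects the tools we need.

\section{Preliminaries}

We write $[k]:=\set{1,\dotsc,k}$, and let $\brJ$ denote an all-ones matrix.
After scaling, the Gram matrix of an $\ETF_\bbC(d,n)$ is the same thing as an $n\times n$ orthogonal projection $\bfG$ with
\begin{equation}
\label{eq.target}
\bfG(i,i)=x:=\tfrac dn,
\quad
|\bfG(i,j)|=\nu:=\bigl(\tfrac{x(1-x)}{n-1}\bigr)^{\frac12}
\end{equation}
for all $i\neq j$.
Passing to $\brI-\bfG$ interchanges $d$ and $n-d$.
If $\bfG_0$ is any $M\times M$ Hermitian matrix whose entries satisfy~\eqref{eq.target}, then
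\begin{equation}
\label{eq.energy}
\Tr(\bfG_0^{}-\bfG_0^2)=\nu^2M(n-M).
\end{equation}
When $\bfG_0$ is a diagonal block of a projection,
the left side is the sum of the squared Frobenius norms of the other blocks in its block row.

\subsection{Hadamard matrices}

A matrix is \textit{flat} if its entries all have the same modulus.
In this paper a \textit{Hadamard matrix} is a flat real orthogonal matrix.
By changing signs of columns, we can make its first row constant.
Hadamard matrices exist in order $2(p+1)$ for every odd prime $p$~\cite{Paley33},
and, for each positive integer $q$, in order $2^tq$ for all large $t$~\cite{Wallis76}.

Hadamard matrices $\bfB_0,\dotsc,\bfB_k$ are \textit{mutually unbiased} if $\bfB_i^*\bfB_j^{}$ is Hadamard whenever $i\neq j$.
For fixed $k$, these exist in order $h^2$ for every sufficiently large Hadamard order $h$.
Indeed, $k$ mutually orthogonal Latin squares of order $h$ exist for large $h$~\cite{ChowlaES60},
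and from these and a Hadamard matrix of order $h$,
Wocjan and Beth~\cite{WocjanB05} construct $k+2$ mutually unbiased bases of $\bbR^{h^2}$.
We take one of them as the standard basis.

\subsection{Radon--Hurwitz matrices}

We say that a matrix has \textit{real type} if it is real, and \textit{imaginary type} if it is $\rmi$ times a real matrix.
Let $\sigma_x,\sigma_y,\sigma_z$ be the Pauli matrices.
If $2^N$ divides $A$, then
\begin{equation}
\label{eq.Pauli}
\sigma_z^{\otimes(i-1)}\otimes\sigma_x\otimes\brI,
\quad
\sigma_z^{\otimes(i-1)}\otimes\sigma_y\otimes\brI,
\quad i\in[N],
\end{equation}
are $2N$ anticommuting Hermitian unitaries of order $A$,
and so solve the Radon--Hurwitz equations $\bfC_i^*\bfC_j^{}+\bfC_j^*\bfC_i^{}=\mathbf 0$, $i\neq j$; see~\cite{FickusGI25}.
Each has one nonzero entry per row, and there are $N$ of each type.
Suppose that $(\bfC_c)$ are distinct members of~\eqref{eq.Pauli},
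that $(\bftau_c)$ are commuting symmetric permutation matrices,
and that $(\pi_c)$ is a probability vector.
Then
\begin{equation}
\label{eq.design}
\textstyle\sum_c\sqrt{\pi_c}\;\bfC_c\otimes\bftau_c
\end{equation}
is a Hermitian unitary, since the cross terms in its square cancel.
This is a complex orthogonal design; cf.~\cite{GeramitaS79}.

\subsection{Sparse tight frames}

The \textit{mass} of a row or column of a matrix is its squared norm.
A \textit{seed} is a real matrix $\bfF$ whose rows are mutually orthogonal and have mass at most $1$.
A row is \textit{closed} if its mass is $1$, and is \textit{open} otherwise.
If every row is closed, then $\bfF^*\bfF$ is a projection.

We regard a real symmetric matrix $\bfP$ as a weighted graph on its indices:
distinct vertices $u,z$ form an \textit{edge} if $\bfP(u,z)\neq0$, and its \textit{weight} is $\bfP(u,z)^2$.
The graph of a seed $\bfF$ is that of $\bfF^*\bfF$, so its vertices are the columns of $\bfF$.
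A vertex \textit{meets} a row if it has a nonzero entry there.

Let $0<g\leq\frac12$.
If a seed has two identical columns of mass $\rho\leq g$,
we can append a row that has entries $\sqrt{g-\rho}$ and $-\sqrt{g-\rho}$ in these columns and is zero elsewhere.
The result is a seed in which both columns have mass $g$.
We call this \textit{topping up} the pair.
To close open rows, we use the following form of Spectral Tetris~\cite{CasazzaFMWZ11,CasazzaFHWZ12}.

\begin{lemma}
\label{lem.tetris}
Let $0<g\leq\frac12$, and choose $k$ rows of a seed, with masses $\rho_1,\dotsc,\rho_k$.
Let $L$ be a multiple of $4$ such that $gL\geq5k$ and $gL+\sum_i\rho_i\in\bbZ$.
Then we can append zero rows, followed by $L$ columns of mass $g$ called \emph{fillers},
to obtain a seed in which:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item the chosen rows and the new rows are closed, and fillers meet no other rows;
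\item each filler meets at most four rows, at most one of them chosen, and each row meets at most $\frac1g+8$ fillers;
\item fillers that meet different chosen rows are not adjacent.
\end{enumerate}
\end{lemma}

\subsection{Rounding}

We use a standard variant of the Beck--Fiala theorem.

\begin{lemma}[cf.~\cite{BeckF81}]
\label{lem.round}
Consider finitely many probability vectors and finitely many real linear forms in their entries.
Suppose that for each entry, the absolute values of its coefficients sum to at most $b$.
Then each vector can be replaced by a point mass in its support so that no form changes by more than $2b$.
\end{lemma}

The appendix contains proofs of Lemmas~\ref{lem.tetris} and~\ref{lem.round}.
We also use the following three facts.
A graph of maximum degree at most $D$ has a proper $(D+1)$-coloring whose color classes differ in size by at most one~\cite{HajnalS70}.
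For every large $v$ there is a graph on $v$ vertices, with degrees bounded by an absolute constant,
in which every set of $k\leq\frac v2$ vertices has at least $k$ outgoing edges~\cite{HooryLW06}; we call it an \textit{expander}.
Finally, every large odd integer $q$ is a sum of three primes, each of which is $(\frac13+o(1))q$~\cite{MatomakiMS17}.

\section{Flattening Sparse Gram Matrices}

Let $\bfP$ be a real symmetric matrix whose vertices are partitioned into \textit{classes}.
For distinct classes $X$ and $Y$, the \textit{bundle} $XY$ is the set of edges between them,
and $W_{XY}$ is its total weight.
Our aim is to turn each bundle into a flat block.
The role of the complex numbers is already visible for bundles with two edges.

\begin{example}
\label{ex.two}
Let $\bfH$ be a Hadamard matrix of order $m$,
and let $\bfB$ be an $m\times m$ matrix whose only nonzero entries are $a$ and $\rmi b$, where $a,b\in\bbR$.
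Every entry of $\bfH^*\bfB\bfH$ has the form $\frac1m(\pm a\pm\rmi b)$.
This matrix is therefore flat for all $a$ and $b$, and its modulus depends only on $a^2+b^2$.
\end{example}

For larger bundles, we divide the block into cells and arrange for at most two edges to contribute to each cell.
The cells must then be filled exactly.
A unitary of the form~\eqref{eq.design} can distribute an edge among cells in prescribed proportions,
but it imposes the same proportions on every other edge at the same vertex.
The next definition provides a second vertex that cancels this side effect.

Let $\theta\leq\frac14$ be a power of $\frac14$.
A \textit{valve} consists of two vertices $u,u'$ in a class $X$, together with all of their neighbors, subject to the following.
For some distinct classes $Y_0,\dotsc,Y_\Delta$,
the vertex $u$ has one neighbor in each of $Y_0,\dotsc,Y_\Delta$,
the vertex $u'$ has one in each of $Y_1,\dotsc,Y_\Delta$,
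and they have no others.
For each $i\in[\Delta]$, the edges from $u$ and $u'$ to $Y_i$ have weights $\gamma$ and $\gamma'$, respectively, where
\begin{equation}
\label{eq.valve}
\gamma\leq\gamma',\qquad \gamma+\gamma'=\theta W_{XY_i}.
\end{equation}
We call these two edges a \textit{couple}, and call the edge from $u$ to $Y_0$ \textit{flexible}.

Suppose that each pair of distinct classes is labeled either \textit{ordinary} or \textit{reserved}.
We call $\bfP$, with a specified family of valves, a \textit{$(K,\theta)$-skeleton} if the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(S\arabic{enumi})}
\item
No edge lies inside a class, and no vertex has two neighbors in one class.
Each vertex and each bundle has at most $K$ edges.
\item
Each reserved bundle consists of $1/\theta$ edges of equal weight, called \textit{ports}.
The ports and valves are pairwise vertex-disjoint.
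\item
Each ordinary bundle $XY$ contains at most $1/(4\theta)$ couples and exactly two flexible edges,
each of weight between $\frac17\theta W_{XY}$ and $\frac15\theta W_{XY}$.
\end{enumerate}
An edge that is neither flexible nor in a couple is \textit{rigid}.
Note that the number $T$ below does not depend on the size of $\bfP$.

\begin{theorem}
\label{thm.flatten}
For any $K$ and $\theta$, there are arbitrarily large Hadamard orders $T$ with the following property.
For every $(K,\theta)$-skeleton $\bfP$ there are unitaries $\bfR_u\in\bbC^{T\times T}$, one for each vertex, such that:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item
For distinct classes $X,Y$ and any choice of signs, every entry of
\begin{equation}
\label{eq.signed sum}
\textstyle\sum_{u\in X}\sum_{z\in Y}\pm\bfP(u,z)\,\bfR_u^*\bfR_z^{}
\end{equation}
has squared modulus $W_{XY}/T$.
\item
If $XY$ is reserved, then~\eqref{eq.signed sum} has imaginary type.
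\item
If $u$ lies in no valve or port, then $\bfR_u$ is Hadamard.
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{Step 1: Filling the cells.}
Let $N$ be a large power of $4$.
Let $\calC$ be an elementary abelian $2$-group of order $N$, whose elements we call \textit{cells},
and fix a subgroup $\calC_0$ of order $\theta N/4$.
The \textit{items} of a bundle are its rigid edges, its couples and its flexible edges.
We claim that in every bundle, of weight $W$ say,
each item can be given a \textit{profile}, namely a nonnegative function on $\calC$ that sums to the weight of the item, so that:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item
the profiles add up to the constant function $W/N$;
\item
the profile of each rigid edge or couple is constant on its support,
and these supports are disjoint and have sizes that are perfect squares;
\item
the profile of each flexible edge is supported in some $\calC'\in\set{\calC,\calC_0}$,
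and is at most twice its average over $\calC'$;
\item
each cell lies in at most two supports, and the support of a couple meets no other support.
\end{enumerate}

In a reserved bundle, give $\theta N$ cells to each port.
In an ordinary bundle, rescale so that $W=N$.
Here, $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$ with $K$ and $\theta$ fixed.
By~\eqref{eq.valve}, we can give each couple $\theta N$ cells with value $1$.
This leaves $N_1\geq\frac34N$ cells.
Let the flexible edges have weights $\phi_1N$ and $\phi_2N$, and put
\begin{equation*}
h:=1-\phi_1N/N_1,\quad\text{so that}\quad \tfrac{14}{15}\leq h\leq1-\tfrac\theta7.
\end{equation*}
Give a rigid edge of weight $f$ exactly
$\lceil\sqrt{f/h}\,\rceil^2=f/h+O(\sqrt N)$ cells.
Its value on them is at most $h$, and is $h-o(1)$ unless $f\leq\sqrt N$.
When $f\leq\sqrt N$, call its cells \textit{light}.
There are $O(\sqrt N)$ light cells.
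The rigid weights sum to $hN_1-\phi_2N$, so $\phi_2N/h+O(\sqrt N)$ cells remain empty.
Since $\phi_2/h\leq\frac3{14}\theta<\frac14\theta$,
we can arrange for all light and empty cells to lie in $\calC_0$.

Let the second flexible edge raise the total in each light cell to $1$,
and spread the rest of its weight evenly over the empty cells.
Its value there is $h+o(1)<1$.
Its profile is thus at most $1$, while its average over $\calC_0$ is $4\phi_2/\theta\geq\frac47$.
Finally, let the first flexible edge raise the total in every cell to $1$.
This uses exactly its weight, because $W=N$.
Its profile vanishes on the light cells and on the cells of couples,
and is at most $1-h+o(1)\leq\frac43\phi_1+o(1)\leq2\phi_1$ elsewhere.
This proves the claim for some $N$ that depends only on $K$ and $\theta$, which we now fix.

\textit{Step 2: Cosets.}
Let $\lambda:=4^t(N!)^2$, and let $\calL$ be the set of integers $NN'\lambda/q^2$ with $N'\in\set{1,\theta N/4,N}$ and $q\in[\sqrt N]$.
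Take $t\geq N$ so large that $\lambda$ is a Hadamard order and that, for each $a\in\calL$,
there are mutually unbiased Hadamard matrices $\bfB_0^{(a)},\dotsc,\bfB_{K+1}^{(a)}$ of order $a$.
This is possible by Section~II-A, since each $\sqrt a$ is $2^t$ times an integer that does not depend on $t$.
The number $A:=\prod_{a\in\calL}a$ is a multiple of $N^2\lambda$, so there is a cyclic group $\calZ$ for which
\begin{equation*}
\calA:=\calC\times\bbZ_\lambda\times\calC\times\calZ
\end{equation*}
has order $A$.
To each edge $e$ we assign $\lambda$ cosets $(\Lambda_{e,j})_{j\in[\lambda]}$ of subgroups of $\calA$.

A flexible edge receives $\Lambda_{e,j}:=\set0\times\set j\times\calC\times\calZ$, of index $N\lambda$.
A rigid edge whose support has size $q^2$ receives, in any order, the cosets
\begin{equation}
\label{eq.cosets}
\set c\times\bigl(i+\tfrac{\lambda}{q^2}\bbZ_\lambda\bigr)\times\calC\times\calZ,
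\end{equation}
where $c$ ranges over its support and $i\in[\lambda/q^2]$.
These have index $N\lambda/q^2$.
For a couple, let $\calC'$ be the subgroup that (iii) assigns to the flexible edge of its valve.
Both edges of the couple receive the cosets~\eqref{eq.cosets}, in the same order,
but with the third factor replaced by a fixed complement of $\calC'$ in $\calC$.
These have index $N|\calC'|\lambda/q^2$.
In all cases the index lies in $\calL$.

\textit{Step 3: Hadamard matrices with prescribed products.}
Color the bundles greedily with $B:=2K^3$ colors $1,\dotsc,B$,
so that two bundles have different colors if an edge of one shares a vertex with, or is joined by an edge to, an edge of the other.
Give each edge the color of its bundle.
By (S1), any two distinct edges of the same color are disjoint and not joined by an edge, even if they lie in the same bundle.
Also choose a proper vertex coloring $\kappa$ with values in $[K+1]$,
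and orient the edges according to a fixed ordering of the classes.

For each vertex $u$ and $j\in[\lambda]$, let $\bfQ_{u,j}$ be a tensor product with one factor for each $(\beta,a)\in\set{0,\dotsc,B}\times\calL$.
This factor is $\bfB_0^{(a)}$ if $u$ lies on an edge $e$ of color $\beta$ for which $\Lambda_{e,j}$ has index $a$,
and is $\bfB_{\kappa(u)}^{(a)}$ otherwise.
Then $\bfQ_{u,j}$ is Hadamard of order $T_0:=A^{B+1}$.
Suppose $e=(u,z)$ has color $\beta$, and $\Lambda_{e,j}=\alpha^\circ+\calK$ has index $a$.
Then $\bfQ_{u,j}^*\bfQ_{z,j}^{}$ is the identity in the factor $(\beta,a)$.
In every other factor it is Hadamard, because there $u$ and $z$ use different members of the unbiased family.

We relabel the columns of each $\bfQ_{u,j}$ by $\alpha=(\alpha_0,\dotsc,\alpha_B)\in\calA^{B+1}$,
using for each $\beta$ a bijection from $\calA$ to $\prod_{a\in\calL}[a]$.
For $e$ as above, fix a bijection $\iota:\calA/\calK\to[a]$.
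We require the $[a]$-coordinate of $\alpha_\beta$ to be $\iota(\alpha_\beta-\alpha^\circ+\calK)$ at $u$,
and to be $\iota(\alpha_\beta+\calK)$ at $z$.
These requirements are compatible because a vertex lies on at most one edge of each color.
We then have
\begin{equation}
\label{eq.tile}
|(\bfQ_{u,j}^*\bfQ_{z,j}^{})(\alpha,\alpha')|^2
=\begin{cases}a/T_0,&\alpha_\beta^{}-\alpha'_\beta\in\Lambda_{e,j},\\0,&\text{otherwise}.\end{cases}
\end{equation}

\textit{Step 4: Ports and valves.}
For one endpoint $u$ of each port, multiply every $\bfQ_{u,j}$ by $\rmi$.
For each rigid edge, the product in~\eqref{eq.tile} now has a type that does not depend on $j$,
and for ports this type is imaginary.
Assign to each flexible edge a type in each cell, so that any two items whose supports share a cell have opposite types there.
This is possible by (ii) and (iv).

Consider a valve with vertices $u,u'$,
whose flexible edge has weight $\gamma_0$ and profile $(\gamma_0\pi_c)_{c\in\calC'}$.
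Define $\pi'_c$ by
\begin{equation}
\label{eq.complement}
\gamma\pi_c^{}+\gamma'\pi'_c=(\gamma+\gamma')/|\calC'|.
\end{equation}
Since $\pi_c\leq2/|\calC'|$ and $\gamma\leq\gamma'$, both $\pi$ and $\pi'$ are probability vectors.
For $c\in\calC'$, let $\bftau_c$ be the translation of $(\alpha_1,\dotsc,\alpha_B)$ that adds $(c,0,0,0)$ at the color of the flexible edge,
and adds $(0,0,c,0)$ at the color of each couple of this valve.
From~\eqref{eq.Pauli}, choose distinct matrices $\bfC_c$, acting on $\alpha_0$, of the types assigned to the flexible edge,
and also distinct matrices $\bfC'_c$ of the opposite types.
Multiply each $\bfQ_{u,j}$ and $\bfQ_{u',j}$ on the right by the respective unitaries
\begin{equation*}
\bfO:=\sum_{c\in\calC'}\sqrt{\pi_c}\,\bfC_c\otimes\bftau_c,
\quad
\bfO':=\sum_{c\in\calC'}\sqrt{\pi'_c}\,\bfC'_c\otimes\bftau_c.
\end{equation*}
This affects no rigid edge, and by (S2) the matrices at the neighbors of $u$ and $u'$ remain those of Step~3.
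For each edge at $u$ or $u'$, the product in~\eqref{eq.tile} becomes a sum over $c\in\calC'$ of matrices supported on disjoint translates of $\Lambda_{e,j}$.
The nonzero entries of the $c$th term have squared modulus $\pi_ca/T_0$ and the type of $\bfC_c$ for an edge at $u$.
For an edge at $u'$, they have squared modulus $\pi'_ca/T_0$ and the type of $\bfC'_c$.

\textit{Step 5: Conclusion.}
Fix a bundle of color $\beta$ and weight $W$, and a position $(\alpha,\alpha')$.
Let $c$ be the first coordinate of $\alpha_\beta^{}-\alpha'_\beta$, and consider the numbers
\begin{equation}
\label{eq.contributions}
\bfP(u,z)\,(\bfQ_{u,j}^*\bfQ_{z,j}^{})(\alpha,\alpha'),
\end{equation}
where $(u,z)$ ranges over the bundle and $j$ over $[\lambda]$.
An item contributes only if its support contains $c$, and then it does so for exactly one $j$.
A rigid or flexible edge contributes one number, of the type it has at $c$,
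whose squared modulus is $N\lambda/T_0$ times the value of its profile at $c$.
A couple contributes one real and one imaginary number.
By~\eqref{eq.complement}, their squared moduli sum to $(\gamma+\gamma')N\lambda/(q^2T_0)$,
which is again $N\lambda/T_0$ times the value of its profile.

By (i) and (iv), the nonzero numbers in~\eqref{eq.contributions} thus consist of at most one real number and at most one imaginary number,
and every signed sum of them has squared modulus $\lambda W/T_0$.
In a reserved bundle, only the imaginary number occurs.
Now take a Hadamard matrix $\bfH$ of order $\lambda$, and let
\begin{equation*}
T:=\lambda T_0,\qquad
\bfR_u:=\Bigl(\textstyle\bigoplus_{j\in[\lambda]}\bfQ_{u,j}\Bigr)(\bfH\otimes\brI).
\end{equation*}
Each entry of~\eqref{eq.signed sum} is $1/\lambda$ times a signed sum of the numbers~\eqref{eq.contributions}, or the conjugate of one.
This gives (a) and (b), and (c) holds by construction.
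\end{proof}

\section{Constructing Skeletons}

We next construct seeds whose Gram matrices are skeletons with prescribed bundle weights.
Throughout this section, we consider a sequence of inputs in which the number $v$ of classes tends to infinity,
and conclusions are asserted for all but finitely many terms.
All estimates are uniform over the classes, and no constant depends on the rate of convergence in any $o(\cdot)$ term.
Some classes are labeled \textit{standard}, and we always assume the following.
\begin{enumerate}
\item[(L1)]
Each class lies in $o(v)$ reserved pairs, and all but $o(v)$ classes are standard.
\end{enumerate}

\begin{lemma}
\label{lem.greedy}
For any positive integers $b,c$ there is a constant $c'$ with the following property.
Suppose we have a list of nonempty sets, each of at most $b$ classes, and each class lies in at most $cv$ of them.
Then we can add $b$ further standard classes to each set so that every \emph{new pair},
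meaning a pair in an enlarged set that involves an added class, is ordinary,
no pair is new for more than $c'$ sets,
and no class lies in more than $c'v$ enlarged sets.
\end{lemma}

\begin{proof}
Add classes one at a time, never using a class that has already been added $4bcv$ times.
There are at most $cv^2$ sets, so this excludes at most $v/4$ classes.
Each class then lies in at most $5bcv$ sets, and so in at most $10b^2cv/c'$ pairs that have already been new $c'$ times.
For $c':=80b^3c$, avoiding such pairs with the fewer than $2b$ current members of a set excludes at most $v/4$ more classes.
By (L1), the other requirements exclude $o(v)$ classes.
\end{proof}

For classes $X,Y$, possibly equal, let $[XY]$ be the symmetric $v\times v$ matrix $\delta_X^{}\delta_Y^*+\delta_Y^{}\delta_X^*$,
where $(\delta_X)$ is the standard basis.
We will correct bundle weights by adding multiples of
\begin{equation}
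\label{eq.cycle}
[X_1Y_1]-[Y_1X_2]+[X_2Y_2]-[Y_2X_1].
\end{equation}
The next result shows that a sparse family of such corrections, chosen in advance, is enough.
Here $\norm{\cdot}_\infty$ denotes the largest modulus of an entry.

\begin{lemma}
\label{lem.cycles}
There are an absolute constant $c_0$ and a list of $4$-cycles $X_1Y_1X_2Y_2$, each on four distinct classes and with ordinary sides, such that:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item
any two classes lie together in at most $c_0$ of these cycles;
\item
every real symmetric $\bfD$ that has zero row sums and is supported on the ordinary pairs
is a combination of their matrices~\eqref{eq.cycle} with coefficients of modulus at most $c_0\norm{\bfD}_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\partial$ be the signed vertex-edge incidence matrix of an expander on the classes.
By the max-flow min-cut theorem, every vector $b$ with zero sum equals $\partial f$ for some $f$ with $\norm f_\infty\leq\norm b_\infty$.
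Applying this to each column gives $\bfD=\partial\bfF_1$.
The average of the columns of $\bfF_1$ lies in the kernel of $\partial$, so we may subtract it from each column.
The rows of $\bfF_1$ then sum to zero, and a second application gives
$\bfD=\partial\bfF_2\partial^*$ with $\norm{\bfF_2}_\infty\leq2\norm{\bfD}_\infty$.
Averaging with the transpose writes $\bfD$ as a combination of matrices~\eqref{eq.cycle},
where $X_1X_2$ and $Y_1Y_2$ range over the edges of the expander,
with coefficients of modulus at most $\norm{\bfD}_\infty$.
Each pair of classes is a step of $O(1)$ of these closed walks $X_1Y_1X_2Y_2$.

Some steps are loops or reserved pairs.
For each loop or reserved pair $XY$, use Lemma~\ref{lem.greedy} to choose a walk $XZZ'Y$ with ordinary steps.
Consider the linear map on symmetric matrices that sends each such $[XY]$ to $[XZ]-[ZZ']+[Z'Y]$, and fixes $[XY]$ for ordinary pairs.
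It fixes $\bfD$, and it sends each of our matrices~\eqref{eq.cycle} to an alternating sum
\begin{equation}
\label{eq.walk}
\textstyle\sum_i\bigl([X_iY_i]-[Y_iX_{i+1}]\bigr)
\end{equation}
along a closed walk of length at most $12$ with ordinary steps.
Each pair is still a step of $O(1)$ walks, so each class lies on $O(v)$ walks.
Use Lemma~\ref{lem.greedy} again to choose two further classes $Z,Z'$ for each walk,
and put $\chi(X,Y):=[XY]-[YZ]+[ZZ']-[Z'X]$.
Then~\eqref{eq.walk} equals $\sum_i(\chi(X_i,Y_i)-\chi(X_{i+1},Y_i))$.
The cycles $XYZZ'$ that occur here satisfy (b).
They satisfy (a) because each pair in such a cycle is either a step of the walk or a new pair.
\end{proof}

We also need to distribute the fillers of Lemma~\ref{lem.tetris} among the classes.
Two distinct vertices of a graph are \textit{near} if their distance is at most $3$.

\begin{lemma}
\label{lem.place}
For every $D$ there is a constant $E$, depending only on $D$, with the following property.
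Consider a graph with maximum degree at most $D$ and weights in $[0,1]$,
whose vertices consist of \emph{roots} and $k_0v$ \emph{fillers}, where $k_0=\Theta(v)$.
Suppose the roots have been placed in classes, $O(v)$ in each,
with $O(1)$ near pairs between any two distinct classes.
Then we can place $k_0$ fillers in each class so that:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item
a filler and any other vertex within distance $2$ of it lie in distinct classes that form an ordinary pair;
\item
there are $O(1)$ near pairs between any two distinct classes;
\item
for some numbers $\ell_X=O(1)$, the edges in each ordinary bundle $XY$ that have a filler as an endpoint have total weight within $E$ of $\ell_X+\ell_Y$.
\end{enumerate}
The implied constants in \emph{(b)} and \emph{(c)} depend only on $D$ and on those in the hypotheses.
\end{lemma}

\begin{proof}
By~\cite{HajnalS70}, we can divide the fillers into $D^3+1$ groups of size $\Theta(v^2)$, none of which contains a near pair.
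We place one group $\calG$ at a time.
For the vertices placed so far, we maintain (a), (b) and the bound $O(v)$ on class sizes.

Say that a class $Y$ is \textit{forbidden} for a filler $z$ if some other placed vertex within distance $2$ of $z$ lies in $Y$,
or in a class that forms a reserved pair with $Y$.
Each filler has $o(v)$ forbidden classes, and each class is forbidden for $o(v^2)$ fillers.
Moreover, if $XY$ is ordinary, then $Y$ is forbidden for only $o(v)$ of the fillers in $\calG$ that have a neighbor in $X$.
Indeed, such a neighbor belongs to a near pair that joins $X$ to one of $o(v)$ other classes, and (b) applies.

We first place $\calG$ fractionally.
Start with $p_z(Y)=1/v$ for all $z\in\calG$ and all $Y$.
For each forbidden $(z,Y)$, there are $(1-o(1))|\calG|v$ pairs $(z',Y')$ for which none of $(z,Y')$, $(z',Y)$, $(z',Y')$ is forbidden.
Apply the average, over these pairs, of the operation that subtracts $1/v$ at $(z,Y)$ and $(z',Y')$ and adds $1/v$ at $(z,Y')$ and $(z',Y)$.
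This preserves row and column sums.
The forbidden entries form an $o(1)$ fraction of every row and column,
so all these operations together change each other entry by $o(1/v)$.
We obtain probability vectors $p_z$ that vanish at forbidden classes, equal $(1+o(1))/v$ elsewhere,
and satisfy $\sum_zp_z(Y)=|\calG|/v$.

Apply Lemma~\ref{lem.round} to the following forms:
the number of fillers added to each class,
and the weight and the number of near pairs added between each two distinct classes.
These are linear because $\calG$ contains no near pair, and we may take $b=1+D+D^3$.
Before rounding, $O(1)$ near pairs are added between any two classes, so (b) persists.
Before rounding, the weight added to an ordinary bundle $XY$ is $\ell_X^\calG+\ell_Y^\calG+o(1)$,
where $v\ell_X^\calG=O(v)$ is the total weight of the edges from $\calG$ to vertices already in $X$.
Summing over the groups gives (c), with an error bound that depends only on $D$.

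The number of fillers in each class now differs from $k_0$ by at most a constant that depends only on $D$.
We move fillers one at a time from a class $X$ with a surplus to a class $Y$ with a deficit.
By (a) and (b), the class $Y$ is forbidden for only $o(v)$ fillers in $X$, so we can do this while keeping (a).
A move only affects pairs of classes that include its source or its target,
and changes each weight by at most $2D$ and each count of near pairs by at most $2D^3$.
Hence (b) and (c) persist, with a larger constant $E$ that still depends only on $D$.
\end{proof}

Now fix $\eps\in(0,\frac12]$ and an even integer $\Delta\geq4/\eps$.
For $g\in[\frac\eps2,\frac12]$, which may vary with $v$, let
\begin{equation}
\label{eq.w}
\bar\gamma:=\tfrac{g(1-g)}\Delta\leq\tfrac{g^2}2,
\qquad
w:=\tfrac{\bar\gamma}{\theta}\bigl(2-\tfrac1{3\Delta}\bigr).
\end{equation}
We prescribe class sizes $k_X$ and positive weights $w_{XY}=w_{YX}$, for $X\neq Y$, subject to (L1) and the following.
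\begin{enumerate}
\item[(L2)]
$4$ divides $v$, and $k_X=(1+o(1))\frac{wv}{g(1-g)}$.
\item[(L3)]
For reserved pairs, $w_{XY}\leq w+o(1)$.
For ordinary pairs, $w_{XY}=w+o(1)$, and $w_{XY}=w_X$ depends only on $X$ whenever $Y$ is standard.
\item[(L4)]
There are $\Delta$ specified \textit{interface classes}, any two of which form an ordinary pair.
\end{enumerate}
The total mass $g\sum_Xk_X$ need not be an integer, so we leave one row open.
Let $\rho$ be the fractional part of this total mass, and let
\begin{equation}
\label{eq.y}
\bfy:=\sqrt{\rho/\Delta}\;(1,\dotsc,1)\in\bbR^{1\times\Delta}.
\end{equation}

\begin{theorem}
\label{thm.skeleton}
There are $K$ and $\theta$, depending only on $\eps$ and $\Delta$, such that $w\geq2$ for all $g\in[\frac\eps2,\frac12]$ and the following holds.
Under \emph{(L1)--(L4)}, there is a seed $\bfF$ with $k_X$ vertices in each class $X$, all of mass $g$, such that:
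\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item
No edge lies inside a class.
All rows but one are closed.
The open row equals $\bfy$ on $\Delta$ \emph{interface vertices}, one in each interface class, and is zero elsewhere.
\item
If $\sum_{Y\neq X}W_{XY}=\sum_{Y\neq X}w_{XY}$ for every $X$,
then $W_{XY}=w_{XY}$ for all $X\neq Y$,
and $\bfF^*\bfF$ is a $(K,\theta)$-skeleton whose valves and ports avoid the interface vertices.
\end{enumerate}
\end{theorem}

\begin{proof}
We take a direct sum of small seeds, called \textit{pieces}, and complete it with Lemma~\ref{lem.tetris}.
The vertices of the pieces are the roots.
In the completed seed, each vertex will meet at most $4$ rows, and each row will meet at most $\Delta+\frac2\eps+11$ vertices.
This bounds the degrees by some $D=D(\eps,\Delta)$.
Take $E$ from Lemma~\ref{lem.place}, with $E\geq1$, and fix an integer $j_0$ such that $j_0\bar\gamma\geq10c_0E$ for all $g$.

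\textit{Step 1: Stars.}
For $0\leq\gamma_0\leq\bar\gamma$, put $\gamma:=\bar\gamma-\gamma_0/\Delta$,
$a:=(g-\gamma_0/g)^{\frac12}$ and $a':=a(\gamma_0/\gamma)^{\frac12}/\Delta$.
Consider the $2\times(\Delta+2)$ matrix
\begin{equation*}
\begin{bmatrix}
\sqrt g&\sqrt{\gamma_0/g}&\sqrt{\gamma/g}&\cdots&\sqrt{\gamma/g}\\
0&a&-a'&\cdots&-a'
\end{bmatrix}.
\end{equation*}
We call its columns the \textit{center}, the \textit{tip} and the $\Delta$ \textit{leaves}.
Its rows are orthogonal.
The first is closed, and the second has mass at most $2g\leq1$.
The center and tip have mass $g$, and each leaf has mass at most $g/2+2g/\Delta^2\leq g$.
Topping up the leaves in pairs gives a seed that we call a \textit{star}.
If $\gamma_0=0$, we delete the tip and the second row, and call the star \textit{tipless}.
The center is joined to the tip with weight $\gamma_0$ and to each leaf with weight $\gamma$.
It meets only a closed row, so it will acquire no other neighbors.

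\textit{Step 2: Valves and switches.}
List each ordinary pair twice and each cycle of Lemma~\ref{lem.cycles} $j_0$ times,
and apply Lemma~\ref{lem.greedy} with $b=2\Delta$.

For each listed pair $XY_0$, let $Y_1,\dotsc,Y_\Delta$ be $\Delta$ of its added classes.
Take a tipless star, and a star with
\begin{equation*}
\gamma_0:=\Delta(2\bar\gamma-\theta w_X)=\tfrac13\bar\gamma+o(1).
\end{equation*}
Place both centers in $X$, the tip in $Y_0$, and one leaf of each star in each of $Y_1,\dotsc,Y_\Delta$.
These pieces will be the valves.
By (L3) and~\eqref{eq.w}, for each $i\in[\Delta]$,
\begin{equation}
\label{eq.tuned}
\gamma+\bar\gamma=\theta w_{XY_i},
\qquad
\tfrac{\gamma_0}{\theta w_{XY_0}}=\tfrac1{6-1/\Delta}+o(1)\in\bigl[\tfrac17,\tfrac15\bigr].
\end{equation}

For each listed cycle $X_1Y_1X_2Y_2$, take the direct sum of four stars, with centers $u_1,\dotsc,u_4$.
The first and third have $\gamma_0=\bar\gamma$, and their tips go in $Y_1$ and $Y_2$, respectively.
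Each of these two stars has one leaf in each of the first $\Delta$ added classes.
The second and fourth are tipless, and each has one leaf in each of the other $\Delta$ added classes.
Given $t\in[0,1]$, replace the four centers by the columns
\begin{align*}
\sqrt t\,u_1+\sqrt{1-t}\,u_2,&\quad \sqrt{1-t}\,u_3+\sqrt t\,u_4&&\text{in }X_1,\\
\sqrt{1-t}\,u_1-\sqrt t\,u_2,&\quad \sqrt t\,u_3-\sqrt{1-t}\,u_4&&\text{in }X_2.
\end{align*}
These are mutually orthogonal and have mass $g$, and the inner products of the rows are unchanged.
We call this piece a \textit{switch}.
The weight that it puts between $X_1$ or $X_2$ and a class of leaves does not depend on $t$.
Thus, moving $t$ away from $\frac12$ changes the matrix $(W_{XY})$ by $(t-\frac12)\bar\gamma$ times~\eqref{eq.cycle}, and creates no new edges.
For now, set $t=\frac12$.

\textit{Step 3: The other pieces.}
Top up the columns of $\bfy$ in pairs, and place one of them in each interface class.
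At this point each ordinary bundle has weight at most some constant $c_1$ that does not depend on $\theta$,
and the reserved bundles are empty.

For $0<f\leq g^2$, a \textit{link} is the $2\times2$ seed with rows $(\frac12(g\pm\sqrt f))^{\frac12}(1,\pm1)$.
It has two vertices of mass $g$, joined with weight $f$.
Add at most $c_1/g^2+1$ links across each ordinary pair, to bring its weight to exactly $c_1$.
Across each reserved pair, add $1/\theta$ links of weight $\theta w_{XY}\leq2\bar\gamma\leq g^2$.
The latter will be the ports, and they add $o(v)$ vertices to each class.
Each class thus has at most $c_2v$ roots, for an integer $c_2$ that does not depend on $\theta$.
Let $k_0:=\min_Xk_X-c_2v$, and add $1\times1$ seeds $[\sqrt g]$ until each class $X$ has exactly $k_X-k_0=(c_2+o(1))v$ roots.

We now fix $\theta$ so small that, for all $g$, we have $w\geq\max\set{2,5c_1}$ and, by (L2), $gk_0\geq5(c_2+1)v$.

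\textit{Step 4: Fillers.}
No piece has more rows than columns, and $g\sum_Xk_X-\rho$ is an integer.
Lemma~\ref{lem.tetris} therefore closes all open rows other than $\bfy$, using $k_0v$ fillers.
By parts (b) and (c) of that lemma, roots from different pieces are never near.
By Lemmas~\ref{lem.greedy} and~\ref{lem.cycles}(a), any two classes share $O(1)$ pieces.
We can thus place the fillers by Lemma~\ref{lem.place}.
Call the resulting seed $\bfF$.

If two roots are adjacent or have a common neighbor,
then they both meet rows of one star, of one link or of the interface piece,
or else they are both neighbors of one of the four new columns of a switch.
In each case they lie in different classes.
Together with Lemma~\ref{lem.place}(a) and (b), this gives (S1) for some $K=K(\eps,\Delta)$.
It also shows that reserved bundles contain only ports, so (S2) holds.
In particular, (a) holds for all settings of the switches.

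\textit{Step 5: Exact weights.}
The switches do not affect the sums $\sum_{Y\neq X}W_{XY}$.
We may thus assume that the hypothesis of (b) holds,
so that the matrix $\bfD$ with zero diagonal and entries $w_{XY}-W_{XY}$ has zero row sums.
It vanishes on reserved pairs.
By Lemma~\ref{lem.place}(c), there are numbers $\ell'_X=O(1)$ such that, on ordinary pairs,
\begin{equation*}
|\bfD(X,Y)-\ell'_X-\ell'_Y|\leq E+o(1).
\end{equation*}
Let $\bar\ell$ be the mean of these numbers.
Averaging over $Y$ gives $|\ell'_X+\bar\ell|\leq E+o(1)$,
and then averaging over $X$ gives $|2\bar\ell|\leq E+o(1)$.
Hence $\norm{\bfD}_\infty\leq5E$.
By Lemma~\ref{lem.cycles}, the matrix $\bfD$ is a combination of the matrices of our cycles with coefficients of modulus at most $5c_0E\leq\frac12j_0\bar\gamma$.
We can therefore set the switches so that $W_{XY}=w_{XY}$ for all $X\neq Y$.

Now~\eqref{eq.tuned} gives~\eqref{eq.valve} with $\gamma'=\bar\gamma$, as well as the bounds on flexible edges in (S3).
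The couples in an ordinary bundle $XY$ have total weight at most $c_1\leq\frac14W_{XY}$,
so there are at most $1/(4\theta)$ of them.
\end{proof}

\section{Asymptotic Existence of Complex ETFs}

Theorem~\ref{thm.flatten} produces blocks whose sizes are multiples of $T$.
To reach every $n$, we use one additional small block.
It will be attached to the others by the vectors in the next lemma.

For $k\geq2$, let $I_k:=\set{t-\frac{k+1}2:t\in[k]}$.
Fix $s_1,s_2\geq2$ and put $s:=s_1s_2$.
For $\xi$ in the grid $\set{0,\dotsc,s_1-1}\times\set{0,\dotsc,s_2-1}$, the functions
\begin{equation*}
\chi_\xi(t):=\exp\bigl(2\pi\rmi(\tfrac{\xi_1t_1}{s_1}+\tfrac{\xi_2t_2}{s_2})\bigr),
\quad t\in I_{s_1}\times I_{s_2},
\end{equation*}
form an orthogonal basis.
Call a function $\varphi$ \textit{symmetric} if $\varphi(-t)=\overline{\varphi(t)}$.
If $\varphi=\sum_\xi\hat\varphi(\xi)\chi_\xi$ is symmetric and unimodular, then $\hat\varphi$ is a real unit vector.
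We call such a $\hat\varphi$ \textit{admissible} if it is supported on a single row or column of the grid.
Each standard basis vector $\delta_\xi$ is admissible.
Write $\bfE_\xi:=\delta_\xi^{}\delta_\xi^*$ and $\bfV:=\frac1s\brI$.

\begin{lemma}
\label{lem.border}
There is a constant $b=b(s_1,s_2)$ such that for every real $\beta$ and every integer $k\geq b(1+|\beta|)$,
there are admissible vectors $\hat\varphi_1,\dotsc,\hat\varphi_k$ with
\begin{equation}
\label{eq.border}
\textstyle\sum_{i=1}^k\hat\varphi_i^{}\hat\varphi_i^*=k\bfV+\beta(\bfE_0-\bfV),
\end{equation}
at most $\frac ks+b(1+|\beta|)$ of which are nonzero at any given $\xi$.
\end{lemma}

\begin{proof}
Fix $i\in\set{1,2}$.
The symmetric unimodular functions $\varphi$ on $I_{s_i}$, with $\varphi(0)=1$ if $0\in I_{s_i}$, form a torus.
Let $\Gamma$ be its subgroup of elements with $\varphi^3=1$, and let $\Psi(\varphi):=\varphi\varphi^*-\brI$.
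Each off-diagonal entry of $\Psi$ is a character that is nontrivial on $\Gamma$,
so $\Psi$ sums to zero over each coset of $\Gamma$.
It follows that each difference $\Psi(\varphi)-\Psi(\varphi')$ is a sum of $|\Gamma|$ values of $\Psi$,
and that these differences span the real span $\mathcal V$ of all values of $\Psi$.
The torus is connected, so we can choose $\dim\mathcal V$ curves in it along which the initial derivatives of $\Psi$ form a basis for $\mathcal V$.
By the inverse function theorem, every sufficiently small element of $\mathcal V$ is a sum of $\dim\mathcal V$ differences,
and hence of $|\Gamma|\dim\mathcal V$ values.
Now $\brJ-\brI=\Psi(1)\in\mathcal V$.
By repeating such sums, we find a multiple $L_i$ of $s$ such that for every $\beta\in[0,s]$,
some $L_i$ of these functions satisfy $\sum\varphi\varphi^*=L_i\brI+\beta(\brJ-\brI)$.

Regard them as functions of $t_i$ on $I_{s_1}\times I_{s_2}$, and multiply them by any $\chi_\xi$.
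This gives admissible vectors supported on the grid line $l$ through $\xi$ in direction $i$, with
$\sum\hat\varphi\hat\varphi^*=L_i\bfV_l+\beta(\bfE_\xi-\bfV_l)$,
where $\bfV_l$ is the average of $\bfE_{\xi'}$ over $\xi'\in l$.
Adding $L_i/s_i$ copies of $\delta_{\xi'}$ for each $\xi'\notin l$ replaces the term $L_i\bfV_l$ by $(L_is/s_i)\bfV$.
If $l$ is the line through $0$ in direction $1$, and $l(\xi)$ is the line through $\xi$ in direction $2$, then
\begin{equation*}
\bfE_0-\bfV=(\bfE_0-\bfV_l)+\tfrac1{s_1}\textstyle\sum_{\xi\in l}(\bfE_\xi-\bfV_{l(\xi)}).
\end{equation*}
Combining these $1+s_1$ families gives~\eqref{eq.border} for all $\beta\in[0,s]$, with $k$ equal to a fixed multiple $L$ of $s$.

In general, choose an integer $j\equiv k\pmod s$ with $0\leq\beta-j<s$.
Take the $L$ vectors for $\beta-j$, together with $a:=(k-L-j)/s$ copies of each $\delta_\xi$ with $\xi\neq0$, and $a+j$ copies of $\delta_0$.
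These satisfy~\eqref{eq.border}.
Since $|j|\leq|\beta|+s$, the multiplicities are nonnegative and obey the stated bound once $b$ is large enough.
\end{proof}

\begin{theorem}
\label{thm.main}
For every $\eps>0$ there is an $n_0$ such that an $\ETF_\bbC(d,n)$ exists for all integers $n\geq n_0$ and $d\in[\eps n,(1-\eps)n]$.
\end{theorem}

\begin{proof}
We may assume that $\eps\leq x=d/n\leq\frac12$.
It suffices to take any sequence of such pairs with $n\to\infty$,
and to construct a projection that satisfies~\eqref{eq.target} for all but finitely many of them.
Let $g:=x-\nu$, which lies in $[\frac\eps2,\frac12]$ for large $n$.

\textit{Step 1: Parameters.}
Fix $\Delta$, take $K$ and $\theta$ from Theorem~\ref{thm.skeleton}, and define $w$ by~\eqref{eq.w}.
Take $T\geq2+20/\eps$ from Theorem~\ref{thm.flatten}.
Let $C\geq4$ be a power of $4$ such that $\sqrt{wT/C}\leq\eps/4$ for all $g$.
The constants $\Delta,K,\theta,T,C$ depend only on $\eps$.
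Choose $s_1\equiv1$ and $s_2\equiv n$ modulo $8CT$, both tending to infinity,
but so slowly that $s=s_1s_2$ and $b(s_1,s_2)$ are at most $\log n$.
Then $Q:=(n-s)/(4CT)$ is an even integer.

By the prime number theorem, there is an odd prime $p$ such that $m:=2C(p+1)$ satisfies $\nu^2Tm^2=w+o(1)$.
Let $v$ be the largest multiple of $4$ with $\frac v2(p+1)\leq Q$.
Both $p$ and $v$ are $\Theta(\sqrt n)$.
The remainder $Q-\frac v2(p+1)$ is even and less than $2(p+1)$,
so it is a sum of $\lfloor\sqrt v\rfloor$ even numbers $R_i=O(\sqrt v)$.
Write each $3p+R_i$ as a sum of three almost equal primes.
This gives
\begin{equation*}
\textstyle Q=\sum_{i=1}^{v/2}(p_i+1),
\end{equation*}
where each $p_i=(1+o(1))p$ is prime, and all but $O(\sqrt v)$ of them equal $p$.
For each $i$, create two \textit{twin} classes $X$, each with $m_X:=2C(p_i+1)$, and call them standard if $p_i=p$.
Put $M_X:=Tm_X$ and $k_X:=m_X-C$.
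Then
\begin{equation*}
\textstyle n=s+\sum_XM_X,\qquad \nu M_X=\sqrt{wT}+o(1).
\end{equation*}
Since $n=(1+o(1))vmT$ and $\nu^2n=(1+o(1))g(1-g)$, condition (L2) holds.
Define $\rho$ and $\bfy$ as in~\eqref{eq.y}.

Class $X$ will have $M_X$ vertices.
Of these, $Tk_X$ will come from $T$ copies of a skeleton,
and the other $CT$ from an auxiliary seed that we construct first.

\textit{Step 2: The auxiliary seed.}
For $\xi$ in the grid of Lemma~\ref{lem.border}, let $g_\xi:=g$ if $\xi\neq0$, and let $g_0:=g+s\nu$.
We claim that there are admissible vectors $\hat\varphi_Y$, equal for twins, such that
\begin{equation}
\label{eq.border rows}
\textstyle\nu^2s\sum_YM_Y\hat\varphi_Y^{}\hat\varphi_Y^*=\diag\bigl(g_\xi(1-g_\xi)\bigr).
\end{equation}
The $g_\xi$ are the eigenvalues of the $s\times s$ matrix $g\brI+\nu\brJ$.
By~\eqref{eq.energy}, the right side of~\eqref{eq.border rows} therefore equals
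$\nu^2s(n-s)\bfV+\beta_0(\bfE_0-\bfV)$ for some $\beta_0=O(s\nu)$.
Take $\hat\varphi_Y=\delta_0$ for nonstandard $Y$.
After dividing by $2\nu^2sTm$, what remains is an instance of~\eqref{eq.border} in which $k$ is the number of standard twin pairs and $\beta=O(\sqrt v)$.
Lemma~\ref{lem.border} proves the claim.

Form a matrix with rows indexed by $\xi$.
It has $s$ \textit{border} columns $\sqrt{g_\xi}\,\delta_\xi$, which belong to no class,
and one column $z_Y$ in each class $Y$, given by
\begin{equation*}
z_Y(\xi):=\nu\sqrt{sM_Y/g_\xi}\;\hat\varphi_Y(\xi).
\end{equation*}
By~\eqref{eq.border rows}, its rows are orthonormal.
Each $z_Y$ has mass $o(1)$, and we top these up in twin pairs.
Each $\hat\varphi_Y$ has at most $\max\set{s_1,s_2}$ nonzero entries, and at most $v/s+O(\sqrt v\log n)$ of these vectors are nonzero at any $\xi$.
Since $s_1,s_2\to\infty$, each $z_Y$ is thus adjacent to $o(v)$ of the others.
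Choose $\Delta$ interface classes whose vertices $z_Y$ are pairwise nonadjacent.

Next, let $\bfS$ be the $C\times C$ tensor power of the $4\times4$ matrix $2\brI-\brJ$.
It is symmetric, with entries $\pm1$ and unit diagonal.
Let $\bfH_0$ be the corresponding tensor power of a Hadamard matrix of order $4$ with constant first row.
Its rows $\omega$ are eigenvectors of $\bfS$, with eigenvalues $\sigma_\omega=\pm\sqrt C$ that sum to $C$.
For each class $X$ and each $\omega$, take a $1\times1$ seed whose vertex, called an \textit{anchor}, lies in $X$ and has mass
$g+\nu M_X\sigma_\omega/C$.
This lies in $(0,1)$ by our choice of $C$.

Take the direct sum of all these seeds and of $T$ copies of $\bfy$,
where each copy has one vertex in each interface class.
We close its open rows by Lemma~\ref{lem.tetris}, using $v(CT-C-1)$ fillers.
There are at most $Cv+\frac v2+T$ open rows, so our choice of $T$ provides enough fillers.
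The integrality hypothesis holds because the resulting total mass is
\begin{multline}
\label{eq.total mass}
sx+\textstyle\sum_X(CTg+\nu M_X)+T\rho\\
=d-T\bigl(g\textstyle\sum_Xk_X-\rho\bigr)\in\bbZ.
\end{multline}
The result is our auxiliary seed.
We call an edge of it \textit{thin} unless it has a border endpoint or joins two vertices from the copies of $\bfy$.

\textit{Step 3: Separating the thin edges.}
We claim that these fillers can be placed, $CT-C-1$ in each class,
so that no thin edge lies inside a class or joins two interface classes,
and no two thin edges join the same pair of classes.

Put a dummy edge between each two interface classes.
A \textit{loop} is a thin edge inside a class,
and a \textit{clash} is a pair of thin or dummy edges that join the same two distinct classes.
Among all placements with the right class sizes,
choose one with the fewest loops and, subject to that, the fewest clashes.
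Edges without a filler endpoint cause no loops, and no clashes among themselves.
Also, the neighbors of a filler that are not fillers all meet one formerly open row, and so lie in distinct classes.
Thus every loop has a filler endpoint, and every clash has a filler that lies on exactly one of its two edges.

Suppose there is a loop or, failing that, a clash, and let $z\in X$ be such a filler.
Each class is joined to $o(v)$ others, and contains an endpoint of only $O(1)$ edges that involve fillers.
So all but $o(v)$ of the $\Theta(v)$ fillers $z'$ satisfy the following conditions, where $X'$ is the class of $z'$:
we have $X'\neq X$;
no neighbor of $z$ lies in $X'$ or in a class joined to $X'$;
and no neighbor of $z'$ lies in $X$ or in a class joined to $X$.
Exchange $z$ with such a $z'$.
Afterward, every edge at $z$ or $z'$ joins two distinct classes that were not previously joined.
If there was a loop, there are now fewer.
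If there was none, then no edge at $z$ clashes with an edge at $z'$,
so we have removed a clash and created none.
Either outcome contradicts minimality, which proves the claim.

\textit{Step 4: The projection.}
Call a pair $XY$ reserved if a thin edge joins it, and let $f_{XY}\leq1$ be the weight of that edge.
For ordinary pairs let $f_{XY}:=0$.
Define
\begin{equation}
\label{eq.targets}
w_{XY}:=\nu^2Tm_Xm_Y-f_{XY}/T.
\end{equation}
These numbers are positive, and (L1)--(L4) hold.
Let $\bfF$ be the seed given by Theorem~\ref{thm.skeleton}, and let $\bfP:=\bfF^*\bfF$.

Take $T$ copies of $\bfF$, and glue them to the auxiliary seed:
identify the open row and the interface vertices of the $t$th copy of $\bfF$ with the row and vertices of the $t$th copy of $\bfy$.
Each identified row keeps its entries on the auxiliary fillers.
The resulting matrix has $n$ columns and orthonormal rows, so its Gram matrix $\bfPi$ is a real projection.
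By~\eqref{eq.total mass}, it has rank $d$.
Its restriction to the copies of $\bfF$ is $\bfP\otimes\brI$.
Its only other edges are the thin edges and the edges from the border to the vertices $z_Y$.
In particular, its restrictions to the border and to each class are diagonal.

\textit{Step 5: Conjugation.}
For each class $X$, let $\bfH_X$ be the tensor product of $\bfH_0$ with a Hadamard matrix of order $m_X/C$ whose first row is constant.
Call a row of $\bfH_X$ \textit{spare} if it is the tensor product of some $\omega$ with that constant row.
Label the other $k_X$ rows as $\bfh_u$, where $u$ ranges over the vertices of $\bfF$ in $X$.
For the moment, let $\bfR_u$ be arbitrary $T\times T$ unitaries.

We define a unitary $\bfU_X$ with one row for each of the $M_X$ vertices of $\bfPi$ in $X$.
The $T$ copies of $u$ receive the rows of $\bfh_u\otimes\bfR_u$.
The other $CT$ vertices receive the tensor products of the spare rows with the rows of a Hadamard matrix of order $T$ whose first row is constant.
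Among these, the anchor for $\omega$ receives the row that equals $\omega$ tensored with a constant vector.
For the border, use the unitary with rows $s^{-\frac12}\chi_\xi^*$.
Let $\bfU$ be the direct sum of these unitaries, and let $\bfG:=\bfU^*\bfPi\bfU$.

The diagonal block of $\bfG$ at the border is $g\brI+\nu\brJ$.
Every vertex in $X$ other than an anchor has mass $g$, so the diagonal block at $X$ is
\begin{equation*}
g\brI+\sum_\omega\tfrac{\nu M_X\sigma_\omega}{C}\,\omega^*\omega\otimes\tfrac{C}{M_X}\brJ
=g\brI+\nu\,\bfS\otimes\brJ.
\end{equation*}
Since $g+\nu=x$, all of these blocks satisfy~\eqref{eq.target}.
The entry of $\bfPi$ between the border vertex $\xi$ and $z_Y$ is $\nu\sqrt{sM_Y}\,\hat\varphi_Y(\xi)$,
and the row of $\bfU_Y$ at $z_Y$ has entries $\pm M_Y^{-1/2}$.
The block of $\bfG$ between the border and $Y$ therefore has entries $\pm\nu\varphi_Y(t)$, which have modulus $\nu$.

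Now apply~\eqref{eq.energy} to the block row of $X$.
Conjugation by $\bfU$ preserves the Frobenius norm of each block, so
\begin{equation*}
\textstyle\nu^2sM_X+\sum_{Y\neq X}(TW_{XY}+f_{XY})=\nu^2M_X(n-M_X).
\end{equation*}
By~\eqref{eq.targets}, this says that $\sum_{Y\neq X}W_{XY}=\sum_{Y\neq X}w_{XY}$.
Theorem~\ref{thm.skeleton}(b) then shows that $\bfP$ is a $(K,\theta)$-skeleton with $W_{XY}=w_{XY}$.
We may therefore take the $\bfR_u$ to be the unitaries of Theorem~\ref{thm.flatten}.

For distinct classes $X$ and $Y$, the copies of $\bfF$ contribute
\begin{equation*}
\textstyle\sum_{u\in X}\sum_{z\in Y}\bfP(u,z)\,(\bfh_u^*\bfh_z^{})\otimes(\bfR_u^*\bfR_z^{})
\end{equation*}
to the corresponding block of $\bfG$.
By Theorem~\ref{thm.flatten}(a), every entry of this matrix has squared modulus $w_{XY}/(Tm_Xm_Y)$.
If $XY$ is ordinary, this equals $\nu^2$, and there is no other contribution.
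If $XY$ is reserved, this matrix has imaginary type, and one thin edge also contributes.
The rows of $\bfU_X$ and $\bfU_Y$ at the endpoints of that edge are real and flat;
for an interface vertex, this is Theorem~\ref{thm.flatten}(c).
So the thin edge contributes real entries of squared modulus $f_{XY}/(M_XM_Y)$.
As in Example~\ref{ex.two}, every entry of the block has squared modulus
\begin{equation*}
\tfrac{w_{XY}}{Tm_Xm_Y}+\tfrac{f_{XY}}{T^2m_Xm_Y}=\nu^2.
\end{equation*}
Thus, the projection $\bfG$ satisfies~\eqref{eq.target}.
\end{proof}

\begin{corollary}\
\label{cor.main}
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item
The proportion of $d\in[n]$ for which an $\ETF_\bbC(d,n)$ exists tends to $1$ as $n\to\infty$.
\item
Let $n\geq n_0(\eps)$, and let $d/r$ be an integer in $[\eps n,(1-\eps)n]$.
Then an $\EITFF_\bbC(d,r,n)$ exists, and so does an $\EITFF_\bbR(d,r,n)$ if $r$ is even.
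\item
For all large $d$, quaternionic ETFs exist throughout the range~\eqref{eq.CKM}.
\item
For all large $d$, there is an $\ETF_\bbC(d,n)$ for which none of $d$, $n-d$ and $n-1$ divides the product of the other two.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows by letting $\eps\to0$.
For (b), tensor each vector of an $\ETF_\bbC(d/r,n)$ with the identity of order $r$.
In the real case, first replace each entry $a+\rmi b$ by $\left[\begin{smallmatrix}a&-b\\b&\phantom{-}a\end{smallmatrix}\right]$, as in~\cite{Hoggar77},
and then tensor with the identity of order $r/2$.
Part (c) holds because every complex ETF is a quaternionic one, and $4-2\sqrt2>1$.
For (d), take $n=3d+2$ with $d>2$.
The product $(n-d)(n-1)$ is congruent to $2$ modulo $d$.
The product $d(n-1)$ is congruent to $2$ modulo $d+1$, which divides $n-d$.
Finally, $n-1$ is coprime to $d$ and larger than $n-d$.
\end{proof}

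\begin{remark}
Theorem~\ref{thm.main} has no real analogue.
If an $\ETF_\bbR(d,n)$ exists with $1<d<n-1$ and $n\neq2d$,
then $d(n-1)/(n-d)$ is the square of an odd integer~\cite{SustikTDH07}.
Our projection $\bfPi$ is nevertheless real.
Complex numbers enter only through the block diagonal unitary $\bfU$.
\end{remark}

\section{Conclusions and Future Work}

When $d/n$ stays away from $0$ and $1$, there are only finitely many pairs $(d,n)$ for which a complex ETF fails to exist.
In this range the existence problem has an asymptotic solution, as Wilson's theorem~\cite{Wilson75} provides for block designs,
but here there are no divisibility conditions.
In particular, the Welch bound is the exact value of the line packing problem in complex projective space for almost all pairs $d\leq n$.

Three questions remain.
First, we have made no attempt to bound $n_0(\eps)$.
It would be interesting to know the largest exponent $c$ for which complex ETFs exist whenever $d$ is large and $2d\leq n\leq d^{c-o(1)}$.
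Second, our method only gives EITFFs in which $r$ divides $d$,
and one can ask whether Corollary~\ref{cor.main}(b) holds over $\bbC$ without this hypothesis, for each fixed $r$.
Third, it would be useful to find the smallest complex ETF that violates Fickus's divisibility condition.

\appendix

\begin{proof}[Proof of Lemma~\ref{lem.tetris}]
The number $gL-\sum_i(1-\rho_i)$ is an integer, and is at least $4k$.
Append this many zero rows.
Represent the $i$th chosen row by an interval of length $1-\rho_i$, and each new row by a unit interval.
Lay these intervals end to end, with at least four unit intervals after each chosen one.
Cut the resulting segment into $L/4$ parts of length $4g\leq2$.
Each part overlaps, in positive length, at most one chosen interval and at most three of the unit intervals.

For each part, create four columns as follows.
Assign distinct rows $\bfh$ of a Hadamard matrix of order $4$ to the intervals that the part overlaps.
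If an overlap has length $l$, put $\sqrt l\,\bfh$ in the corresponding row of the seed, and put zeros in all remaining rows.
Each new column has mass $g$.
The rows remain orthogonal, and each gains a mass equal to the length of its interval.
This gives (a).
An interval overlaps at most $\frac1{4g}+2$ parts, which gives (b).
A part that overlaps a chosen interval reaches at most two unit intervals on either side of it.
Parts that overlap different chosen intervals therefore share no row, which gives (c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.round}]
Suppose that exactly $k>0$ entries lie strictly between $0$ and $1$.
They belong to at most $k/2$ of the vectors.
Call a form \textit{active} if the absolute values of its coefficients on these entries sum to more than $2b$.
Fewer than $k/2$ forms are active.
Hence some nonzero perturbation of these $k$ entries preserves the sum of each vector and the value of each active form.
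Move in this direction until another entry reaches $0$ or $1$, and repeat.
A form does not change while it is active, and changes by at most $2b$ afterward.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BeckF81}
J.~Beck and T.~Fiala, ``\,`Integer-making' theorems,'' \emph{Discrete Appl. Math.}, vol.~3, pp.~1--8, 1981.

\bibitem{CasazzaFHWZ12}
P.~G.~Casazza, M.~Fickus, A.~Heinecke, Y.~Wang and Z.~Zhou, ``Spectral Tetris fusion frame constructions,'' \emph{J. Fourier Anal. Appl.}, vol.~18, pp.~828--851, 2012.

\bibitem{CasazzaFMWZ11}
P.~G.~Casazza, M.~Fickus, D.~G.~Mixon, Y.~Wang and Z.~Zhou, ``Constructing tight fusion frames,'' \emph{Appl. Comput. Harmon. Anal.}, vol.~30, pp.~175--187, 2011.

\bibitem{ChowlaES60}
S.~Chowla, P.~Erd\H{o}s and E.~G.~Straus, ``On the maximal number of pairwise orthogonal Latin squares of a given order,'' \emph{Canad. J. Math.}, vol.~12, pp.~204--208, 1960.

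\bibitem{CohnKM16}
H.~Cohn, A.~Kumar and G.~Minton, ``Optimal simplices and codes in projective spaces,'' \emph{Geom. Topol.}, vol.~20, pp.~1289--1357, 2016.

\bibitem{FallonI25}
K.~Fallon and J.~W.~Iverson, ``On the optimal arrangement of $2d$ lines in $\bbC^d$,'' \emph{Inf. Inference}, vol.~14, 2025.

\bibitem{FallonI26}
K.~Fallon and J.~W.~Iverson, ``Conference signals: Applications, existence, and constructions,'' arXiv:2610.09169.

\bibitem{FickusGI25}
M.~Fickus, E.~Gomez-Leos and J.~W.~Iverson, ``Radon--Hurwitz Grassmannian codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~71, 2025.

\bibitem{FickusIJM24}
M.~Fickus, J.~W.~Iverson, J.~Jasper and D.~G.~Mixon, ``Totally symmetric Grassmannian codes,'' arXiv:2406.19542.

\bibitem{FickusJ19}
M.~Fickus and J.~Jasper, ``Equiangular tight frames from group divisible designs,'' \emph{Des. Codes Cryptogr.}, vol.~87, pp.~1673--1697, 2019.

\bibitem{FickusJM26}
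M.~Fickus, J.~Jasper and D.~G.~Mixon, ``The Singer--Zauner gap for equiangular tight frames,'' arXiv:2605.28738.

\bibitem{FickusM16}
M.~Fickus and D.~G.~Mixon, ``Tables of the existence of equiangular tight frames,'' arXiv:1504.00253.

\bibitem{FickusMT12}
M.~Fickus, D.~G.~Mixon and J.~C.~Tremain, ``Steiner equiangular tight frames,'' \emph{Linear Algebra Appl.}, vol.~436, pp.~1014--1027, 2012.

\bibitem{GeramitaS79}
A.~V.~Geramita and J.~Seberry, \emph{Orthogonal Designs: Quadratic Forms and Hadamard Matrices}. Marcel Dekker, 1979.

\bibitem{Glazyrin26}
A.~Glazyrin, ``New constructions of optimal arrangements of $2d$ lines in $\bbC^d$,'' arXiv:2608.16116.

\bibitem{GoethalsS70}
J.~M.~Goethals and J.~J.~Seidel, ``Strongly regular graphs derived from combinatorial designs,'' \emph{Canad. J. Math.}, vol.~22, pp.~597--614, 1970.

\bibitem{HajnalS70}
A.~Hajnal and E.~Szemer\'edi, ``Proof of a conjecture of P.~Erd\H{o}s,'' in \emph{Combinatorial Theory and its Applications II}. North-Holland, 1970, pp.~601--623.

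\bibitem{Hoggar77}
S.~G.~Hoggar, ``New sets of equi-isoclinic $n$-planes from old,'' \emph{Proc. Edinb. Math. Soc.}, vol.~20, pp.~287--291, 1977.

\bibitem{HooryLW06}
S.~Hoory, N.~Linial and A.~Wigderson, ``Expander graphs and their applications,'' \emph{Bull. Amer. Math. Soc.}, vol.~43, pp.~439--561, 2006.

\bibitem{IversonJM24}
J.~W.~Iverson, J.~Jasper and D.~G.~Mixon, ``More on the optimal arrangement of $2d$ lines in $\bbC^d$,'' arXiv preprint, 2024.

\bibitem{Keevash14}
P.~Keevash, ``The existence of designs,'' arXiv:1401.3665.

\bibitem{LemmensS73}
P.~W.~H.~Lemmens and J.~J.~Seidel, ``Equi-isoclinic subspaces of Euclidean spaces,'' \emph{Indag. Math.}, vol.~35, pp.~98--107, 1973.

\bibitem{MatomakiMS17}
K.~Matom\"aki, J.~Maynard and X.~Shao, ``Vinogradov's theorem with almost equal summands,'' \emph{Proc. Lond. Math. Soc.}, vol.~115, pp.~323--347, 2017.

\bibitem{Mixon15}
D.~G.~Mixon, ``Conjectures from SampTA,'' \emph{Short, Fat Matrices} (weblog), 2015.

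\bibitem{Paley33}
R.~E.~A.~C.~Paley, ``On orthogonal matrices,'' \emph{J. Math. Phys.}, vol.~12, pp.~311--320, 1933.

\bibitem{StrohmerH03}
T.~Strohmer and R.~W.~Heath, ``Grassmannian frames with applications to coding and communication,'' \emph{Appl. Comput. Harmon. Anal.}, vol.~14, pp.~257--275, 2003.

\bibitem{SustikTDH07}
M.~A.~Sustik, J.~A.~Tropp, I.~S.~Dhillon and R.~W.~Heath, ``On the existence of equiangular tight frames,'' \emph{Linear Algebra Appl.}, vol.~426, pp.~619--635, 2007.

\bibitem{Wallis76}
J.~Seberry Wallis, ``On the existence of Hadamard matrices,'' \emph{J. Combin. Theory Ser. A}, vol.~21, pp.~188--195, 1976.

\bibitem{Welch74}
L.~R.~Welch, ``Lower bounds on the maximum cross correlation of signals,'' \emph{IEEE Trans. Inform. Theory}, vol.~20, pp.~397--399, 1974.

\bibitem{Wilson75}
R.~M.~Wilson, ``An existence theory for pairwise balanced designs, III: Proof of the existence conjectures,'' \emph{J. Combin. Theory Ser. A}, vol.~18, pp.~71--79, 1975.

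\bibitem{WocjanB05}
P.~Wocjan and T.~Beth, ``New construction of mutually unbiased bases in square dimensions,'' \emph{Quantum Inf. Comput.}, vol.~5, pp.~93--101, 2005.

\bibitem{XiaZG05}
P.~Xia, S.~Zhou and G.~B.~Giannakis, ``Achieving the Welch bound with difference sets,'' \emph{IEEE Trans. Inform. Theory}, vol.~51, pp.~1900--1907, 2005.

\end{thebibliography}

\end{document}
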